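# Quantum symmetric pairs as Weyl invariants of quantum cluster algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a quantum cluster Poisson algebra to every Satake diagram of finite type, and prove that the universal ıquantum group is exactly its subalgebra of Weyl group invariants. This gives cluster realisations of all ıquantum groups and determines their images, answering two questions of Song. In simply laced types we deduce bases with positive structure constants, including for pairs that are not quasi-split.

## 1. Introduction

Let $\mathfrak g$ be semisimple with simple roots $\alpha_i$ ($i\in I$), where short roots have squared length 2. Put $d_i=(\alpha_i,\alpha_i)/2$, $a_{ij}=(\alpha_i,\alpha_j)/d_i$, $q_i=q^{d_i}$ and $\mathbb F=\mathbb Q(q^{1/2})$.

The Drinfeld double $\widetilde U$ is generated by $E_i,F_i$ and commuting invertible elements $K_i,K_i'$. Conjugation by $K_i$, and by $K_i'^{-1}$, multiplies $E_j$ by $q^{(\alpha_i,\alpha_j)}$ and $F_j$ by the inverse scalar. The other relations are the quantum Serre relations and
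$$[E_i,F_j]=\delta_{ij}(K_i-K_i')/(q_i-q_i^{-1}).$$

Let $(I=I_\bullet\sqcup I_\circ,\tau)$ be a Satake diagram; we allow $I_\bullet=I$. Let $w_0,w_\bullet$ be the longest elements for $I,I_\bullet$. The *universal ıquantum group* $\widetilde U^\imath\subset\widetilde U$ of [WZ] is generated by
$$B_i=F_i+T_{w_\bullet}(E_{\tau i})K_i',\quad (K_iK'_{\tau i})^{\pm1}\qquad(i\in I_\circ),$$
$$B_j=F_j,\quad E_j,\quad K_j^{\pm1},\quad K_j'^{\pm1}\qquad(j\in I_\bullet).$$
Here $T_{w_\bullet}$ is Lusztig's $T''_{w_\bullet,+1}$. Letzter's coideal subalgebras are central reductions of $\widetilde U^\imath$.

### Previous results

* For quantum groups, cluster realisations are due to Schrader–Shapiro [SS], Ip [Ip] and Goncharov–Shen [GS]. Goncharov and Shen conjectured that the image consists of the Weyl invariants. Shen [Sh] proved this in types ADE and obtained a positive basis.
* Song [So], building on Chekhov–Shapiro [CS], constructed a cluster realisation in type AI. He left open its image and the construction in other types.
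* Choi [Ch] constructed a birational Weyl group action in type AI at $q=1$. He determined the image of Song's map for $\mathrm{AI}_n$ at $q=1$ when $n$ is odd.
* Lu–Wang [LW] obtained positive bases in quasi-split ADE types from quiver varieties.

### New results

Define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$, and put $\sigma(i)=\tau(i^*)$. Let $W^\sigma$ be the group of $\sigma$-fixed elements of the Weyl group. In §4 we concatenate reduced words for $w_\bullet$ and $w_0$ and close up the result with the twist $\sigma$. This defines an explicit seed, with quantum torus $\mathcal T$, skew field $\mathcal F$, and algebra of universally Laurent elements $\mathcal O$.

**Theorem A.** *For every Satake diagram of finite type there are a faithful action of $W^\sigma$ on $\mathcal F$ and an algebra isomorphism*
$$\phi:\widetilde U^\imath\xrightarrow{\ \sim\ }\mathcal O\cap\mathcal F^{W^\sigma}.$$

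**Theorem B.** *Suppose that $\mathfrak g$ is simple and not $\mathfrak{sl}_2$ or $\mathfrak{sl}_3$, and that the diagram is not $\mathrm{AI}_{2n}$. Use a bipartite word for $w_0$.*

1. *$W^\sigma$ acts by quasi-cluster automorphisms, so $\widetilde U^\imath\cong\mathcal O^{W^\sigma}$.*
2. *If $\mathfrak g$ is simply laced, orbit sums of quantum theta functions form a basis of $\widetilde U^\imath$ with structure constants in $\mathbb N[q^{\pm1/2}]$. This basis contains a nonzero multiple of each generator.*

In type $\mathrm{AI}_n$, Theorem A determines the image of Song's embedding at the quantum level for all $n$ (§9). For $I_\bullet=I$ it describes $\widetilde U$ itself as an algebra of Weyl invariants, including in types B, C, F and G.

Outside the cases of Theorem B, we claim only that the action is birational. We do not treat relative braid group symmetries or the dependence on the reduced words.

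The proof borrows three ideas. The degeneration to a Heisenberg double is due to Kolb–Yakimov [KY]. Screening operators and dominant monomials come from the theory of $q$-characters [FM]. Reflections given by mutation along cycles appear in [GS, IIO].

## 2. Conventions and quoted results

For a lattice $\Lambda$ with an integral skew form, $\mathcal T(\Lambda)$ is the $\mathbb F$-algebra with basis $X^\lambda$ and product $X^\lambda X^\mu=q^{\langle\lambda,\mu\rangle/2}X^{\lambda+\mu}$. We write $x*\nu$ for $x$ with all exponents shifted by $\nu$. Given a translation-invariant total order on $\Lambda$, let $v(x)$ be the lowest exponent of $x\ne0$. This extends to a valuation on the skew field.

A *seed* is a basis of $\Lambda$ with some *mutable* members $e$, each with a multiplier $d$ such that $\langle e,\Lambda\rangle\subset2d\mathbb Z$. Put $b=\langle e,\lambda\rangle/2d$. Conjugation by the quantum dilogarithm of $X^e$ is the automorphism $\mathsf m_e$ of the skew field with
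$$\mathsf m_e(X^\lambda)=X^\lambda\prod_{s=1}^{b}(1+q^{d(2s-1)}X^e)\qquad(b\ge0).$$
In particular,
$$\mathsf m_e(X^\lambda)=X^\lambda+X^{\lambda+e}\quad(b=1),\qquad \mathsf m_e(X^\lambda+X^{\lambda+e})=X^\lambda\quad(b=-1),\tag{2.1}$$
and $X^\lambda\in\mathsf m_e(\mathcal T)$ whenever $b\le0$.

Mutation replaces $e$ by $-e$, and each other basis vector $\lambda$ by $\mathsf t_e(\lambda)=\lambda+\max(0,-b)e$. Successive mutations at $e,e',\dots$ give the chart $\mathsf m_e\mathsf m_{e'}\cdots(\mathcal T)$. The algebra $\mathcal O$ is the intersection of all charts.

**(Q1)** $\mathcal O=\mathcal T\cap\bigcap_e\mathsf m_e(\mathcal T)$, where $e$ runs over the mutable vectors of one seed. This is [BZ, Theorem 5.1] applied to the framed seed; see [So, §4.2].

For $J\subset I$, let $A_J$ be generated by $\theta_i$ ($i\in J$) subject to the quantum Serre relations, with weights $|\theta_i|=\alpha_i$. Lusztig's skew derivations send $\theta_j$ to $\delta_{ij}$ and satisfy
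$$r_i(xy)=q^{(\alpha_i,|y|)}r_i(x)y+xr_i(y),\qquad {}_ir(xy)={}_ir(x)y+q^{(\alpha_i,|x|)}x\,{}_ir(y).$$
On the free algebra they kill the Serre elements. On $A_J$ each family has common kernel $\mathbb F$. The same holds with $q^{-1}$ in place of $q$ [Lu].

**(Q2)** $A_J$ has a nonzero central element of weight $2\rho_J$ [Ca].

**(Q3)** Let $(i_1,\dots,i_N)$ be a reduced word for the longest element for $J$. Let $y_k$ be quantum torus variables with $y_ky_l=q^{(\alpha_{i_k},\alpha_{i_l})}y_ly_k$ for $k<l$. Then Feigin's map $\theta_j\mapsto\sum_{i_k=j}y_k$ is an injective homomorphism [Be].

**(Q4)** Put $\mathrm{ad}(E_j)x=E_jx-K_jxK_j^{-1}E_j$. For $a\in I_\circ$, the element $T_{w_\bullet}(E_a)$ has weight $w_\bullet\alpha_a$, lies in $\mathrm{ad}(A_{I_\bullet})E_a$, and is killed by $\mathrm{ad}(E_j)$ for all $j\in I_\bullet$ [Ko, §§3–4].

**(Q5)** Let $\{\theta_{\mathbf a}\}$ and $\{\theta_{\mathbf b}\}$ be monomial bases of $A_I$ and $A_{I_\bullet}$. Then $\widetilde U^\imath$ is spanned by the products $B_{\mathbf a}E_{\mathbf b}K$, with $K$ a Laurent monomial in its Cartan generators [WZ, Proposition 2.6].

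## 3. One reduced word

In this section $\mathbf i=(i_1,\dots,i_N)$ is a reduced word for the longest element $w$ for $J$, and $*$ refers to $J$. Put $w_k=s_{i_1}\cdots s_{i_k}$ and $\beta_k=w_{k-1}\alpha_{i_k}$.

Let $\Lambda_{\mathbf i}$ have basis $\epsilon_k$, weights $|\epsilon_k|=\beta_k$, and form $\langle\epsilon_k,\epsilon_l\rangle=-(\beta_k,\beta_l)$ for $k<l$. Write $\lambda_k$ for the coefficient of $\epsilon_k$ in $\lambda$. For any weight $\mu$ of $\mathfrak g$, put
$$h(\mu)=\sum_k\mu(\alpha_{i_k}^\vee)\epsilon_k,\qquad \eta_k=\epsilon_k+\sum_{l<k}a_{i_li_k}\epsilon_l .$$
We have $w_{l-1}\mu-w_l\mu=\mu(\alpha_{i_l}^\vee)\beta_l$ and $(w_{l-1}\mu+w_l\mu,\beta_l)=0$. Telescoping gives
$$\begin{aligned}|\eta_k|&=\alpha_{i_k},&\langle\eta_k,\lambda\rangle&=2d_{i_k}\lambda_k-(\alpha_{i_k},|\lambda|),\\ |h(\mu)|&=\mu-w\mu,&\langle h(\mu),\lambda\rangle&=-(\mu+w\mu,|\lambda|).\end{aligned}\tag{3.1}$$
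Thus $\langle\eta_k,\eta_l\rangle=(\alpha_{i_k},\alpha_{i_l})$ for $k<l$. By (Q3), the map $\psi:\theta_j\mapsto S_j=\sum_{i_k=j}X^{\eta_k}$ is injective.

With $[n]_j=(q_j^n-q_j^{-n})/(q_j-q_j^{-1})$, define on homogeneous elements
$$D_jX^\lambda=\sum_{i_k=j}[\lambda_k]_jX^{\lambda+\eta_k},\qquad \Delta_jx=S_jx-q^{-(\alpha_j,|x|)}xS_j.$$
Then
$$\Delta_jx=(q_j-q_j^{-1})q^{-(\alpha_j,|x|)/2}D_jx,\qquad \Delta_j(xy)=\Delta_j(x)y+q^{-(\alpha_j,|x|)}x\Delta_j(y).\tag{3.2}$$

**Lemma 3.1.** *Let $g:A_J\to\mathcal T(\Lambda_{\mathbf i})$ be an injective weight-preserving homomorphism. Let $x\ne0$ be homogeneous, with $xg(a)=q^{(\nu,|a|)}g(a)x$ for all homogeneous $a$. Then $x$ is a multiple of $X^\lambda$, where $\lambda=h((|x|-\nu)/2)$, and $\langle\lambda,\mu\rangle=(\nu,|\mu|)$ for all $\mu$.*

*Proof.* Fix an order. The elements of $A_J$ of height at most $n$ give at least $cn^N$ lowest exponents, all in a ball of radius $O(n)$. So the vectors $v(g(a))$ span $\Lambda_{\mathbf i}\otimes\mathbb Q$.

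Comparing lowest terms now gives $\langle v(x),\mu\rangle=(\nu,|\mu|)$ for all $\mu$. Taking $\mu=\eta_k$ gives the stated value of $v(x)$. The opposite order gives the same value, so $x$ has one term. ∎

Taking $g=\psi$ and $\nu=|x|$ shows that *only scalars are killed by all $D_j$*.

**Proposition 3.2.** *There are unique $u_i,f_i\in\mathcal T(\Lambda_{\mathbf i})$, of weights $-\alpha_i$ and $\alpha_i$, with*
$$D_ju_i=-\delta_{ij},\qquad D_jf_i=\delta_{j,i^*}X^{h(\alpha_j)}.\tag{3.3}$$
*Both families satisfy the Serre relations, and $f:\theta_i\mapsto f_i$ is injective. Moreover,*
$$u_if_j-q^{(\alpha_i,\alpha_j)}f_ju_i=\delta_{ij}\gamma_i\quad\text{with }\gamma_i\in\mathbb F^\times.\tag{3.4}$$

*Proof.* Uniqueness follows from the preceding remark. Let $Z$ be the central element in (Q2). By Lemma 3.1, $\psi(Z)$ is a multiple of a central monomial. Put
$$u_i=\psi(r_iZ)\psi(Z)^{-1},\qquad \bar u_i=\psi({}_irZ)\psi(Z)^{-1}.$$
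Applying $r_i$ and ${}_ir$ to $\theta_jZ=Z\theta_j$ gives
$$\Delta_ju_i=\delta_{ij}(1-q_i^2),\qquad S_j\bar u_i-q^{-(\alpha_i,\alpha_j)}\bar u_iS_j=\delta_{ij}(1-q_i^{-2}).$$
The monomial $H_j=X^{h(\alpha_j)}$ satisfies $xH_j=q^{(\alpha_j-\alpha_{j^*},|x|)}H_jx$. Hence (3.3) holds if $f_{j^*}$ is $H_j\bar u_j$ times a suitable power of $q^{1/2}$.

Regard $u$ and $f$ as maps from the free algebra. By (3.2), $\Delta_ju(a)$ is a nonzero constant times $u({}_jr\,a)$. Similarly $H_j^{-1}\Delta_jf(a)$ is a nonzero constant times $f({}_{j^*}\bar r\,a)$, where the bar replaces $q$ by $q^{-1}$.

The images of the Serre elements are therefore killed by all $D_j$. They have nonzero weight, so they vanish. A nonzero element of minimal height in the kernel of $f$ on $A_J$ would be killed by all ${}_j\bar r$, so $f$ is injective.

Apply $\Delta_k$ to the left side of (3.4). The two terms containing $f_j$ cancel, and the two containing $H_k$ cancel. So the left side is a scalar, and it vanishes for $i\ne j$ by weight.

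If $\gamma_i=0$, apply Lemma 3.1 to $g=f$, $x=u_i$ and $\nu=\alpha_i$. This gives $0=\langle\lambda,\lambda\rangle=-(\alpha_i,\alpha_i)$, a contradiction. ∎

## 4. The seed

### The lattice and its basis

Choose reduced words $\mathbf j$ for $w_\bullet$ and $\mathbf i$ for $w_0$. Objects attached to $\mathbf j$ carry a prime; for them the involution $*$ is $\tau$. Put
$$\widehat\Lambda=\Lambda_{\mathbf j}\oplus\Lambda_{\mathbf i}\oplus\bigoplus_{i\in I}(\mathbb Z\kappa_i\oplus\mathbb Z\kappa_i').$$
Let $|\lambda|'$ and $|\lambda|$ be the weights of the first two components, and put $\operatorname{wt}\lambda=|\lambda|'-|\lambda|$. The last component is the *Cartan part*.

Let $\chi$ be the linear map that vanishes on the first two summands and has $\chi(\kappa_i)=\alpha_i=-\chi(\kappa_i')$. The form on $\widehat\Lambda$ is the sum of the two forms of §3 and
$$(\chi\lambda,\operatorname{wt}\mu)-(\chi\mu,\operatorname{wt}\lambda).$$
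Let $C$ be spanned by $\kappa_j,\kappa_j'$ ($j\in I_\bullet$) and $\kappa_{\tau i}+\kappa_i'$ ($i\in I_\circ$). Put $\Lambda=\Lambda_{\mathbf j}\oplus\Lambda_{\mathbf i}\oplus C$ and $\mathcal T=\mathcal T(\Lambda)$.

Define *colours* by
$$(c_1,\dots,c_\ell)=(\tau\mathbf j,\mathbf i),\qquad c_{k+\ell}=\sigma(c_k).$$
Let $k^+$ be the next integer after $k$ with the same colour. We index the vectors $\epsilon_k,\eta_k$ of the two blocks by *positions* $k\in\mathbb Z/\ell$.

For $1\le k\le\ell$ and $p=k^+$, define $e_k$ as follows.

| Type | Position $k$ | $e_k$ |
|---|---|---|
| 0 | not the last of its colour in its block | $\eta_k-\eta_p$ |
| I | last of colour $j$ in the first block | $\eta_k-h'(\alpha_{\tau j})-\eta_p+\kappa_j$ |
| II | last of colour $i^*$ in the second block, $i\in I_\bullet$ | $\eta_k-h(\alpha_{i^*})-\eta_p+\kappa_i'$ |
| III | last of colour $i^*$ in the second block, $i\in I_\circ$ | $\eta_k-h(\alpha_{i^*})-h'(\alpha_i)-\eta_p+\kappa_{\tau i}+\kappa_i'$ |

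In every case,
$$e_k=-\epsilon_k-\epsilon_{k^+}-\sum_{k<l<k^+}a_{c_lc_k}\epsilon_l\pmod C.\tag{4.1}$$

**Lemma 4.1.** *For $\lambda\in\Lambda$,*
$$\langle e_k,\lambda\rangle=2d_{c_k}(\lambda_k-\lambda_{k^+}).\tag{4.2}$$
*In types 0, I and II this holds for all $\lambda\in\widehat\Lambda$.*

*Proof.* In the first three types $\operatorname{wt}e_k=0$, and substituting (3.1) gives (4.2).

In type III, $\operatorname{wt}e_k=\gamma:=w_\bullet\alpha_i+\alpha_{\tau i}$, and substitution leaves the extra term $(\gamma,|\lambda|'-\chi\lambda)$. The isometry $-w_\bullet\tau$ negates $\gamma$ and fixes the black roots. It also fixes each $\alpha_a-\alpha_{\tau a}$: indeed $w_\bullet\alpha_a-\alpha_a$ lies in the black root lattice and is negated by $w_\bullet$, so it is fixed by $\tau$. Hence the extra term vanishes on $\Lambda$. ∎

The Cartan parts in types I–III form a basis of $C$. The vectors of type 0 form bases of the weight-zero parts of $\Lambda_{\mathbf j}$ and $\Lambda_{\mathbf i}$. So the $e_k$, together with those $\epsilon_k$ for which $\beta_k$ is simple, form a basis of $\Lambda$. **This is our seed.** The $e_k$ are mutable, with multipliers $d_{c_k}$.

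### The order

Give black simple roots height 1. Give white simple roots a common positive integer height exceeding the height of every $w_\bullet\alpha_i-\alpha_i$. Let $\deg\lambda$ be the height of $|\lambda|+|\lambda|'$. Then $\deg e_k=0$ in type 0, and $\deg e_k<0$ otherwise.

Order $\Lambda$ first by $-\deg$, and then lexicographically in the seed basis. Thus all $e_k\succ0$, and $v(x)$ occurs in the top-degree part of $x$.

Call $\lambda$ *dominant* if all $\lambda_k\ge0$. Dominant vectors have nonnegative degree, and only finitely many have a given degree and Cartan part.

### Cycles

For a $\sigma$-orbit $o\subset I$, the positions with colour in $o$ form one orbit of $k\mapsto k^+$. We call it a *cycle*, also denote it by $o$, and write $m$ for its length. A vector is *neutral* if its coordinates on the cycle vanish. We write $\equiv$ for congruence modulo neutral vectors.

The cycle is *exceptional* if $o$ consists of two adjacent nodes, and *ordinary* otherwise. By the classification of Satake diagrams, exceptional cycles occur only in components of type $\mathrm{AI}_{2n}$. There we require the two middle letters to alternate in $\mathbf i$ and to occur an odd number of times in total. The word in §9 has this property. This is the only restriction on the words.

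Starting anywhere, we can number a cycle by $1,\dots,m$ modulo $m$ so that
$$\begin{array}{lll}\text{ordinary:}&k^+=k+1,&e_k\equiv-\epsilon_k-\epsilon_{k+1},\\ \text{exceptional:}&k^+=k+2,&e_k\equiv-\epsilon_k+\epsilon_{k+1}-\epsilon_{k+2}.\end{array}\tag{4.3}$$
By (4.2), $\delta_o=\sum_{k\in o}e_k$ lies in the radical of the form. By (4.1),
$$(\delta_o)_l=-\sum_{c}a_{c_lc},\qquad c\text{ running over the nodes of }o.\tag{4.4}$$

Put $\mathcal O_o=\mathcal T\cap\bigcap_{k\in o}\mathsf m_{e_k}(\mathcal T)$. By (Q1), $\mathcal O=\bigcap_o\mathcal O_o$, and elements of $\mathcal O_o$ stay Laurent under all sequences of mutations in $o$.

### Screening operators

An *arc* is a sequence of positions $k,k^+,k^{++},\dots$ that is increasing in one of the numberings (4.3). Let $d$ be its multiplier.

Given an arc, adjoin one generator to $\Lambda$ to obtain vectors $\zeta_k$, for $k$ in the arc, with $\langle\zeta_k,\lambda\rangle=2d\lambda_k$ and with $\zeta_k=\zeta_{k^+}+e_k$ for consecutive members. This is consistent by (4.2). Put $S=\sum X^{\zeta_k}$. The *screening operator* of the arc is the derivation
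$$\partial x=\frac{[S,x]}{q^d-q^{-d}},\qquad \partial X^\lambda=\sum_k[\lambda_k]_{c_k}X^{\lambda+\zeta_k}.$$
The positions $1\le k\le\ell$ of colour $c$ form an arc, whose operator we call $\partial_c$. By Lemma 4.1, it is defined on all of $\mathcal T(\widehat\Lambda)$.

**Lemma 4.2.** *If a cycle $o$ is partitioned into arcs and $x\in\mathcal T$ is killed by their screening operators, then $x\in\mathcal O_o$.*

*Proof.* Label one arc $1,\dots,r$. Take $\mu$ in the support of $x$ with $\mu_1$ minimal. The term $[\mu_1]X^{\mu+\zeta_1}$ of $\partial x$ could cancel only against terms coming from $\mu+e_1+\dots+e_s$. These vectors have smaller first coordinate, so $\mu_1=0$.

Thus $\lambda_1\ge0$ throughout the support, and symmetrically $\lambda_r\le0$. If $k$ ends an arc, then $k^+$ begins one. So $\langle e_k,\lambda\rangle\le0$ on the support, and $x\in\mathsf m_{e_k}(\mathcal T)$.

Now let $k<r$. Expand $x'=\mathsf m_{e_k}^{-1}x$ in powers of $X^{e_k}$. Its support lies on finitely many lines parallel to $e_k$. By (2.1), $x'$ commutes with $S-X^{\zeta_k}$.

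Choose a linear function that vanishes on $\zeta_k,\zeta_{k+1}$ and equals 1 on the other $\zeta_l$. If some line carries infinitely many terms, take one on which this function is minimal. Its commutator with $X^{\zeta_{k+1}}$ has infinitely many terms. They can cancel only against lines with smaller value, which carry finitely many terms. This is a contradiction, so $x'\in\mathcal T$. ∎

## 5. The embedding

**Proposition 5.1.** *There is an injective homomorphism $\phi:\widetilde U^\imath\to\mathcal T$ with the following properties.*

1. *The Cartan generators map to nonzero multiples of the corresponding monomials in $\mathcal T(C)$.*
2. *The top-degree parts of $\phi(B_i)$ and $\phi(E_j)$ are $f_i$ and $f_j'$.*
3. *All $\partial_c$ kill $\phi(E_j)$. If $k\le\ell$ is the last position of colour $i^*$ and $\lambda=h(\alpha_{i^*})-\eta_k$, then*
$$\partial_c\phi(B_i)=\delta_{c,i^*}X^{\lambda+\zeta_k}-\delta_{c,\tau i}X^{\lambda+e_k+\zeta_{k^+}}.\tag{5.1}$$

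*Proof.* **Construction.** Filter $\widetilde U$ by giving $E_i,K_i$ level 1 and $K_i'$ level $-1$ for white $i$. Inverses have the opposite level, and all other generators have level 0. By the triangular decomposition, the associated graded algebra $\mathcal H$ has the same presentation as $\widetilde U$, except that $K_i'$ is deleted from $[E_i,F_i]$ for white $i$. The generators of $\widetilde U^\imath$ have level 0, so we get a homomorphism $\widetilde U^\imath\to\mathcal H$.

Put $u_i'=f_i'=0$ for white $i$. Define a map $x\mapsto\bar x$ from $\mathcal H$ to $\mathcal T(\widehat\Lambda)$ by
$$\bar F_i=f_i+u_i'*\kappa_i',\qquad \bar E_i=f_i'+u_i*\kappa_i,\qquad \bar K_i=b_iX^{\kappa_i},\qquad \bar K_i'=b_i'X^{\kappa_i'}.$$
The Cartan relations hold by the definition of the form.

In each of $\bar E$ and $\bar F$, both families of summands satisfy the Serre relations. The second summand for $i$ commutes with the first summand for $j$ up to the factor $q^{(\alpha_i,\alpha_j)}$. So the sums satisfy the Serre relations, by the braided coproduct of $A_I$.

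In $[\bar E_i,\bar F_j]$, the terms $[f_i',f_j]$ and $[u_i*\kappa_i,u_j'*\kappa_j']$ vanish. By (3.4), the rest vanishes for $i\ne j$. For $i=j$ it is a nonzero multiple of $X^{\kappa_i}$, plus a nonzero multiple of $X^{\kappa_i'}$ when $i$ is black.

The relations of $\mathcal H$ therefore hold for unique nonzero $b_i$ ($i\in I$) and $b_j'$ ($j\in I_\bullet$). The remaining $b_i'\in\mathbb F^\times$ will be chosen below. Let $\phi$ be the composite map. Its image lies in $\mathcal T$, and (1) holds.

**Injectivity.** All terms of $\phi(B_i)-f_i$ and $\phi(E_j)-f_j'$ have negative degree, which gives (2). So the top part of $\phi(B_{\mathbf a}E_{\mathbf b}K)$ is $f(\theta_{\mathbf a})f'(\theta_{\mathbf b})\phi(K)$. These elements are linearly independent by Proposition 3.2. By (Q5), $\phi$ is injective.

**Screenings.** Along a colour arc, $\zeta_k-\eta_k$ is constant on each block. So, up to a shift, $\partial_c$ acts as $D'_{\tau c}$ on the first block and as $D_c$ on the second.

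By (3.3) and the formula of type I, the contributions of $f_j'$ and $u_j*\kappa_j$ to $\partial_c\bar E_j$ cancel. The contribution of $f_i$ is the first term of (5.1). For black $i$, the formula of type II shows that $u_i'*\kappa_i'$ contributes the second term.

Let $i$ be white, and put $a=\tau i$ and $p=k^+$. Then $\partial_c\bar E_a=-\delta_{ca}X^\pi$, where $\pi=\zeta_p-\eta_p+\kappa_a$. By (3.1),
$$\langle\pi,\mu\rangle=(\alpha_a,|\mu|'-\chi\mu).\tag{5.2}$$
We claim that
$$\partial_c\bar x=-\delta_{ca}f'(r_ax)X^\pi\qquad\text{for }x\in\mathrm{ad}(A_{I_\bullet})E_a.$$
Suppose this holds for $x$ of weight $\gamma$, and let $j$ be black. Then
$$\partial_c\,\overline{\mathrm{ad}(E_j)x}=\bar E_j\,\partial_c\bar x-q^{(\alpha_j,\gamma)}(\partial_c\bar x)\,\bar E_j.$$
By (5.2), the summand $u_j*\kappa_j$ of $\bar E_j$ contributes zero. The summand $f_j'$ reproduces the recursion
$$r_a(\mathrm{ad}(E_j)x)=\theta_jr_a(x)-q^{(\alpha_j,\gamma+\alpha_a)}r_a(x)\theta_j.\tag{5.3}$$
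This proves the claim. A similar induction gives $r_bx=0$ for $b\ne a$.

Hence $P=r_a(T_{w_\bullet}E_a)$ is nonzero. By (Q4) and (5.3), Lemma 3.1 applies to $f'(P)$ with $\nu=-w_\bullet\alpha_a-\alpha_a$. So $f'(P)$ is a nonzero multiple of the monomial with exponent $h'(w_\bullet\alpha_a)=-h'(\alpha_i)$. By the formula of type III, there is a unique $b_i'\ne0$ for which (5.1) holds. ∎

## 6. Reflections

**Lemma 6.1 (rigidity).** *Let $g$ be an $\mathbb F$-automorphism of $\mathcal F$ fixing all central monomials. Suppose that every $\lambda\in\Lambda$ equals $v(x)$ for some $g$-fixed $x\in\mathcal T$. Then $g=1$.*

*Proof.* The map $\gamma(\lambda)=v(gX^\lambda)$ is additive, preserves the form, and fixes the radical. So it is injective, and $v(gx)$ is the minimum of $\gamma$ on the support of $x$. The hypothesis gives $\lambda\preceq\gamma(\lambda)$ for all $\lambda$. Using $-\lambda$ as well gives $\gamma=1$.

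The same fixed elements show that $gX^\lambda=X^\lambda(1+y_\lambda)$, with $y_\lambda=0$ or $v(y_\lambda)\succ0$. We have $v(y_{\lambda\pm\mu})\succeq\min(v(y_\lambda),v(y_\mu))$. So if $g\ne1$, then $v(y_\lambda)$ attains its minimum at a basis vector $\lambda$.

Take a fixed $x$ with $v(x)=\lambda$. Then $gx-x$ has a nonzero term of exponent $\lambda+v(y_\lambda)$, a contradiction. ∎

Exceptional cycles need one computation in rank three. Let $\mathcal M$ be the quantum torus on $\bar\epsilon_1,\bar\epsilon_2,\bar\epsilon_3$ with $\langle\bar\epsilon_k,\bar\epsilon_{k+1}\rangle=-1$, indices modulo 3. Put
$$Y_k=X^{\bar\epsilon_k},\qquad z=X^{-\bar\epsilon_1-\bar\epsilon_2-\bar\epsilon_3},\qquad G_k=Y_k+X^{\bar\epsilon_{k+1}-\bar\epsilon_{k+2}}+Y_k^{-1}.$$

**Lemma 6.2.** *The skew field of $\mathcal M$ is generated by $z$ and the $G_k$. It has an involution fixing the $G_k$ and inverting $z$. The fixed elements of $\mathcal M$ have basis $G_1^aG_2^bG_3^c$ ($a,b,c\ge0$).*

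*Proof.* Put $t=q^{1/2}$ and $\gamma=t-t^{-1}z$. Multiplying out gives the following identities and their cyclic shifts. The first two are the skein relations of [BP].
$$tG_1G_2-t^{-1}G_2G_1=(q-q^{-1})G_3,$$
$$z+z^{-1}=tG_1G_2G_3-qG_1^2-q^{-1}G_2^2-qG_3^2+q+q^{-1},$$
$$\gamma X^{\bar\epsilon_1+\bar\epsilon_2}=G_2Y_1-t^{-1}G_3,\qquad \gamma Y_1=tG_1-zG_2X^{\bar\epsilon_1+\bar\epsilon_2}.$$
The last two give
$$(\gamma^2+zG_2^2)Y_1=t\gamma G_1+t^{-1}zG_2G_3.\tag{6.1}$$

Let $\mathcal K$ be the algebra generated by the $G_k$. By the first relation and comparison of top terms, it is a noetherian domain with the stated basis. Let $\mathcal D$ be its skew field.

In a nonzero element of $\mathcal K$, the highest and lowest total degrees in the $Y_k$ sum to zero. Hence $z\notin\mathcal D$. By the identities, $\operatorname{Frac}\mathcal M=\mathcal D\oplus z\mathcal D$ is a central quadratic extension. This gives the involution, with fixed field $\mathcal D$.

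It remains to prove $\mathcal M\cap\mathcal D=\mathcal K$. First set $t=1$. The map $G:(\mathbb C^\times)^3\to\mathbb C^3$ has logarithmic Jacobian $z^{-1}-z$. By (6.1) it is generically injective on each surface $z=\pm1$. So it contracts no surface.

Suppose that $P(G)/R(G)$ is Laurent, with $P,R$ coprime and $R$ nonconstant. By the degree symmetry, $R(G)$ is not a monomial, so it vanishes on a surface. That surface is contracted into $\{P=R=0\}$, which is impossible. So at $t=1$, every Laurent polynomial that is rational in $G$ is polynomial in $G$.

Now let $V$ be a finite-dimensional space of elements of $\mathcal M\cap\mathcal D$ of top degree at most $n$. Choose a basis of $V$ that is regular at $t=1$ and has linearly independent specialisations.

For a basis element $x$, write $ax=b$ with $a,b\in\mathcal K$, scaled so that $a$ is regular and nonzero at $t=1$. By triangularity, $a$ and $b$ specialise to polynomials in $G$. So $x$ specialises to a polynomial in $G$ of degree at most $n$. Hence $\dim V\le\binom{n+3}{3}$. Since $\mathcal K$ attains this bound, $\mathcal M\cap\mathcal D=\mathcal K$. ∎

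Fix a cycle $o$, numbered as in (4.3), and write $\delta=\delta_o$. Define
$$\begin{array}{lll}\text{ordinary:}&L_k=X^{\epsilon_k}+X^{\epsilon_k+e_k},&\tilde\delta=\delta,\\ \text{exceptional:}&L_k=X^{\epsilon_k}+X^{\epsilon_k+e_k}+X^{\epsilon_k+e_k+e_{k+1}},&\tilde\delta=2\delta.\end{array}$$
By (4.2), the terms of $L_k$ that pair positively with a given $e_l$, $l\in o$, occur as a pair $X^\mu+X^{\mu+e_l}$ with pairing $2d$. So $L_k\in\mathcal O_o$. Also by (4.2), a vector $\lambda$ in the radical has a constant coordinate $\lambda_o$ along the cycle.

**Proposition 6.3.** *There is a unique automorphism $s_o$ of $\mathcal F$ that fixes the neutral monomials and all $L_k$, and sends each central $X^\lambda$ to $X^{\lambda+\lambda_o\tilde\delta}$. Moreover:*

1. *$s_o$ fixes every $x\in\mathcal T$ killed by the $\partial_c$ with $c\in o$.*
2. *If $0\ne x\in\mathcal O_o$ is fixed by $s_o$, then $v(x)_k\ge0$ for all $k\in o$.*

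*Proof.* Every lattice vector is the lowest exponent of a product of elements $L_k$, neutral monomials and powers of $X^\delta$. Uniqueness therefore follows from Lemma 6.1. We construct $s_o$ from an arbitrary numbering.

**Step 1: shortening the cycle.** In the ordinary case, the *main arc* is $1,\dots,m$, and the *terminal position* is $m$. Put
$$\mathsf m=\mathsf m_{e_1}\cdots\mathsf m_{e_{m-1}}.$$
In the exceptional case, the two main arcs consist of the odd and the even positions, and the terminal positions are $m-2,m-1,m$. Put
$$\mathsf m=(\mathsf m_{e_1}\mathsf m_{e_1+e_2})\cdots(\mathsf m_{e_{m-3}}\mathsf m_{e_{m-3}+e_{m-2}}).$$

Both are mutation sequences, by (4.2) and (4.3). In the first, stage $k$ leaves $e_{k+1},\dots,e_{m-1}$ unchanged. In the second, stage $k$ acts by
$$(e_k,e_{k+1})\to(-e_k,e_k+e_{k+1})\to(e_{k+1},-e_k-e_{k+1})$$
and leaves $e_{k+2},\dots,e_{m-2}$ unchanged. Hence $\mathsf m^{-1}\mathcal O_o\subset\mathcal T$. All the mutation vectors are $\succ0$, so $\mathsf m$ preserves $v$.

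For a main arc, let $S^\circ$ be the part of $S$ indexed by terminal positions. We claim that $\mathsf m(S^\circ)=S$. Write $y_l=X^{\zeta_l}$ and apply (2.1). Stage $k$ sends $y_{k^+}$ to $y_k+y_{k^+}$. In the exceptional case it fixes $y_{k+1}+y_{k+3}$. It fixes all other $y_l$ with $l>k$. This proves the claim.

A Laurent polynomial commuting with the elements $S^\circ$ has all terminal coordinates zero on its support. This is clear in the ordinary case. In the exceptional case, commuting with $y_{m-1}$ gives $\lambda_{m-1}=0$. Then no two exponents differ by $e_{m-2}$, so the polynomial commutes with $y_{m-2}$ and $y_m$ separately.

**Step 2: the terminal involution $\iota$.** In the ordinary case, put $e_m^\circ=\delta$ and
$$\iota(X^\lambda)=X^{\lambda+\lambda_m\delta}.$$
This is an involution, because $\delta$ lies in the radical and $\delta_m=-2$.

In the exceptional case, put $e^\circ_{m-2}=e_{m-2}$ and
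$$e^\circ_{m-1}=e_{m-1}+(e_1+e_3+\dots+e_{m-4}),\qquad e^\circ_m=e_m+(e_2+e_4+\dots+e_{m-3}).$$
These vectors sum to $\delta$. With respect to the terminal coordinates, they satisfy (4.2) and (4.3) for an exceptional cycle of length 3.

Index them cyclically and put $\bar\epsilon_k=-(e_k^\circ+e^\circ_{k+1})/2$. These vectors generate a copy of $\mathcal M$, with $z=X^\delta$. Every $\lambda\in\Lambda$ is a sum $\sum\lambda_k\bar\epsilon_k+\lambda^0$, with $\lambda^0$ orthogonal to the $\bar\epsilon_k$. So $\mathcal T\subset\mathcal M\otimes\mathcal T(\Lambda^0)$, where $\Lambda^0$ is the lattice of all $\lambda^0$.

Let $\iota$ be the involution of Lemma 6.2 tensored with the identity. The subalgebra $\mathcal T$ is the fixed algebra of a finite group of sign changes. These fix $z$ and multiply the $G_k$ by signs, so they commute with $\iota$. Hence $\iota$ preserves $\mathcal F$.

In both cases, $\iota$ has the following properties.

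* It fixes monomials whose terminal coordinates vanish.
* It acts on central monomials as required of $s_o$.
* For terminal $k$, it fixes the element $L_k^\circ$ defined like $L_k$ from the vectors $e^\circ$.
* If $0\ne x\in\mathcal T$ is fixed, then $v(x)_m\ge0$.

In the ordinary case, the last property holds because the support contains $v(x)+v(x)_m\delta$. In the exceptional case, it holds because the basis elements $G_1^aG_2^bG_3^c\otimes X^\nu$ have distinct lowest exponents, with terminal coordinates $a,b,c$.

Define $s_o=\mathsf m\,\iota\,\mathsf m^{-1}$. It acts as required on neutral and central monomials.

**Step 3: invariance.** Suppose $x\in\mathcal T$ is killed by the screenings of the main arcs. By Lemma 4.2 and Step 1, $\mathsf m^{-1}x$ is Laurent with vanishing terminal coordinates. So $s_ox=x$. This covers $L_k$ for $k<m$ in the ordinary case, and for $k\le m-3$ in the exceptional case.

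Next let $L=L_m$, or let $L=L_{m-2}$ in the exceptional case. In the screenings of $L$, the only terms that survive are
$$X^{\lambda+\zeta_k}\quad\text{and}\quad-X^{\lambda+e_k+\zeta_{k^+}}.\tag{6.2}$$
Here $(k,\lambda)=(m,\epsilon_m)$ for $L_m$, and $(k,\lambda)=(m-1,\epsilon_{m-2}+e_{m-2})$ for $L_{m-2}$.

The relations $\zeta_l=\zeta_{l^+}+e_l$ show that $[S^\circ,L^\circ]=[S,L]$ for each main arc. The monomials (6.2) commute with $X^{e_l}$ whenever $l$ does not end a main arc, so $\mathsf m$ fixes them. Therefore $\mathsf m^{-1}L-L^\circ$ commutes with the elements $S^\circ$. It follows that $s_oL=L$.

There remains $L_{m-1}$ in the exceptional case. For $m=3$ it equals $L^\circ_{m-1}$, and $\mathsf m=1$. For $m\ge5$, expand
$$L_{k-1}L_{k+1}-q^{\langle\epsilon_{k-1},\epsilon_{k+1}\rangle}L_{k+1}L_{k-1}$$
using (4.2). The result is a nonzero multiple of the neutral shift $L_k*(\epsilon_{k-1}-\epsilon_k+\epsilon_{k+1}+e_{k-1})$, plus a multiple of a neutral monomial if $m=5$. Taking $k=m-1$ shows that $L_{m-1}$ is fixed.

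**Step 4.** By uniqueness, $s_o$ does not depend on the numbering. Choose a numbering in which the main arcs are concatenations of colour arcs. Then Step 3 gives (1).

For (2), choose the numbering in which the given position is $m$. Then $\mathsf m^{-1}x\in\mathcal T$ is fixed by $\iota$ and has lowest exponent $v(x)$. ∎

## 7. Proof of Theorem A

Let $\mathcal R$ be the algebra of elements of $\mathcal O$ fixed by all $s_o$.

**The image lies in $\mathcal R$.** Fix a cycle $o$. The Cartan monomials and the $\phi(E_j)$ are killed by the $\partial_c$ with $c\in o$. So is $\phi(B_i)$ if $i^*\notin o$, since $\tau i=\sigma(i^*)$.

Suppose $i^*\in o$. In (5.1) we have $\lambda=\epsilon_k+\sum_{k<l\le\ell}a_{c_l,i^*}\epsilon_l$. Thus $\lambda\equiv\epsilon_k$, with one exception. If $o$ is exceptional and $k$ is its next-to-last position in $[1,\ell]$, then $\lambda\equiv\epsilon_{m-2}+e_{m-2}$ in the natural numbering.

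Compare (5.1) with (6.2). Subtracting from $\phi(B_i)$ a neutral shift of $L_k$, respectively of $L_{m-2}$, leaves an element killed by these $\partial_c$.

By Lemma 4.2 and Proposition 6.3, every generator lies in $\mathcal O_o$ and is fixed by $s_o$. Hence $\phi(\widetilde U^\imath)\subset\mathcal R$.

**Every dominant vector occurs.** By Proposition 6.3(2), $v(x)$ is dominant for each nonzero $x\in\mathcal R$. Fix weights $\gamma,\gamma'$ and $\kappa\in C$, and consider the space
$$f\big((A_I)_\gamma\big)\,f'\big((A_{I_\bullet})_{\gamma'}\big)\,X^\kappa.$$
Its nonzero elements are top-degree parts of elements of $\phi(\widetilde U^\imath)$, so their lowest exponents are dominant. The number of these exponents is the dimension of the space.

By the injectivity of $f,f'$ and the PBW theorem, this dimension equals the number of dominant vectors with weights $\gamma,\gamma'$ and Cartan part $\kappa$. So for each dominant $\lambda$ there is $x_\lambda\in\phi(\widetilde U^\imath)$ with $v(x_\lambda)=\lambda$, all of whose top-degree terms have the same Cartan part.

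**Surjectivity.** Given $0\ne x\in\mathcal R$, subtract a multiple of $x_{v(x)}$ to raise $v(x)$, and repeat. No new Cartan part appears in the current top degree. So that degree drops after finitely many steps. It cannot become negative, since $v(x)$ is dominant. The process therefore ends at zero, and $\mathcal R=\phi(\widetilde U^\imath)$.

**The group.** Let $\Gamma$ be generated by the $s_o$. By (4.4) applied to $2\rho$, some integer combination of the $\delta_o$ has all coordinates equal to $-2$. So every lattice vector is the lowest exponent of an element of $\mathcal R$ times a central monomial. By Lemma 6.1, $\Gamma$ acts faithfully on the radical.

Over $\mathbb Q$, the radical is the direct sum of the span of the $\delta_o$ and the subspace where all $\lambda_o=0$. The group $\Gamma$ fixes the second summand. The coordinates $\lambda_o$ identify the first summand with the space of $\sigma$-invariant weights.

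By (4.4), $s_o$ acts on that space as the longest element of the parabolic subgroup of $o$. These elements are the standard generators of $W^\sigma$. This group acts faithfully on the space, because $\rho$ is $\sigma$-invariant. Hence $\Gamma\cong W^\sigma$. ∎

## 8. Proof of Theorem B

### The action is quasi-cluster

All cycles are now ordinary, and $\sigma$ preserves the bipartition of $I$. The bipartite word has $\mathsf h\ge4$ alternating factors, where $\mathsf h$ is the Coxeter number. Each factor lists all the nodes of one parity. In particular $m\ge2$. We claim that
$$\min_{k\in o}(e_l)_k=0\qquad\text{for }l\notin o.\tag{8.1}$$
These coordinates are nonnegative by (4.1), and they vanish if $c_l$ has the parity of $o$.

Otherwise, consider the factors having the parity of $o$. There are at least two of them, and at least three if they both begin and end the word. The interval $(l,l^+)$ meets at most one of them, or at most two in the latter case. So it misses one, which proves (8.1).

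Let $\mathsf t=\mathsf t_{e_{m-1}}\cdots\mathsf t_{e_1}$. Its $k$-th factor replaces $\lambda_{k+1}$ by $\min(\lambda_k,\lambda_{k+1})$. Hence
$$(\mathsf t\lambda)_m=\min_{k\in o}\lambda_k.\tag{8.2}$$
After the sequence $\mathsf m$, the mutable vectors are
$$-e_1,\ \dots,\ -e_{m-1},\quad \delta_o-e_{m-1},\quad \mathsf t(e_l)\ \ (l\notin o).$$
The lattice map $\iota$ swaps $-e_{m-1}$ and $\delta_o-e_{m-1}$. It fixes the others, by (8.1) and (8.2).

So $s_o$ is a composite of mutations, a transposition of mutable variables, and a monomial change of frozen variables. This proves (1).

### The basis

Now let $\mathfrak g$ be simply laced. We use the following results of Davison–Mandel [DM, Theorems 1.1 and 1.2(6)].

There are quantum theta functions $\vartheta_\lambda$ ($\lambda\in\Lambda$). They are formal series supported on $\lambda+\sum\mathbb Ne_k$, with lowest term $X^\lambda$. They form a topological basis with structure constants in $\mathbb N[q^{\pm1/2}]$. They depend only on the lattice, the form and the mutable vectors. The theta functions of the seed mutated at $e$ are $\vartheta'_{\mathsf t_e\lambda}=\mathsf m_e^{-1}\vartheta_\lambda$.

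We first check that the theta expansion of $x\in\mathcal O$ is compatible with mutation, as in the classical case [GHKK]. Grade $\Lambda$ so that $e$ has degree 0 and the other mutable vectors have degree 1. Each graded piece of $\mathsf m_e^{-1}\vartheta_\lambda=\vartheta'_{\mathsf t_e\lambda}$ is bounded in both directions along $e$, so it is finite. By symmetry, so is each piece of $\vartheta_\lambda$. The pieces of $\vartheta_\lambda$ therefore lie in $\mathcal T\cap\mathsf m_e\mathcal T$.

The lowest piece is the rank-one theta function: $X^\lambda$ if $\langle e,\lambda\rangle\le0$, and $\mathsf m_eX^\lambda$ otherwise. These form a basis of $\mathcal T\cap\mathsf m_e\mathcal T$. So $x=\sum c_\lambda\vartheta_\lambda$ has finitely many terms in each degree, and $\sum c_\lambda\vartheta'_{\mathsf t_e\lambda}$ is the expansion of $\mathsf m_e^{-1}x$.

Let $x\in\mathcal R$. The map $\iota$ permutes the theta functions of the seed reached by $\mathsf m$. Also $\mathsf t$ commutes with translation by $\delta_o$. So by (8.2), the coefficients $c_\lambda$ are invariant under
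$$\lambda\mapsto\lambda+\big(\min_{k\in o}\lambda_k\big)\delta_o.\tag{8.3}$$
Send $\lambda$ to the $\sigma$-invariant weight with coordinates $\min_{k\in o}\lambda_k$. By (4.4), this maps each orbit of the transformations (8.3) bijectively onto a $W^\sigma$-orbit of weights. Each orbit is therefore finite and contains exactly one dominant vector $\lambda$. Let $\Theta_\lambda$ be the sum of the theta functions in that orbit.

The indices in the expansion of $x$ lie in $\operatorname{supp}x+\sum\mathbb Ne_k$. This set contains only finitely many dominant vectors, because $\deg\ge0$ bounds the coefficients of the $e_k$ of types I–III. So $x$ is a finite combination of the $\Theta_\lambda$.

In particular, $x_\lambda$ is a nonzero multiple of $\Theta_\lambda$ plus a finite combination of $\Theta_\mu$ with $\mu\succ\lambda$. Each such $\mu$ has smaller degree than $\lambda$, or the same degree and Cartan part. By induction, $\Theta_\lambda\in\mathcal R$. Thus the $\Theta_\lambda$ form a basis of $\mathcal R$.

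The coefficient of $\Theta_\nu$ in $\Theta_\lambda\Theta_\mu$ is the coefficient of $\vartheta_\nu$, so it lies in $\mathbb N[q^{\pm1/2}]$.

Finally, let $x$ be the image of a generator. A dominant vector has nonnegative weights $|\lambda|$ and $|\lambda|'$. One of these conditions fails for every exponent of $x$ below the top degree, and for every top exponent plus a vector of types I–III. The failure persists on adding further $e_k$. So $\operatorname{supp}x+\sum\mathbb Ne_k$ contains just one dominant vector, and $x$ is a multiple of one $\Theta_\lambda$. ∎

## 9. Type AI

For $\mathrm{AI}_n$, take
$$\mathbf i=(n,\dots,1)(n,\dots,2)\cdots(n).$$
Let $k(i,t)$ be the $t$-th position in the factor of length $i$. Put
$$X_{i,0}=X^{\epsilon_{k(i,1)}},\qquad X_{i,t}=X^{e_{k(i,t)}}\ \ (1\le t\le i),\qquad X_{i,n+i-j+1}=X_{j,j-i}\ \ (i<j).$$
By (4.1) and (4.2), this identifies our seed with Song's quiver $\Sigma_n$.

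Song sends $B_i$ to the sum of the renormalised monomials ${:}X_{i,0}\cdots X_{i,t}{:}$ for $0\le t\le n$. The sum of the first $i$ terms satisfies the equations (3.3) for $f_i$. The sum of the remaining terms, shifted by $-\kappa_i-\kappa_i'$, satisfies those for $u_i$. Also $X^{\kappa_i+\kappa_i'}={:}X_{i,0}^2X_{i,1}\cdots X_{i,n}{:}$.

So our generators and Song's agree up to nonzero scalars, and Theorem A gives the following.

**Corollary.** *For every $n\ge1$, the image of Song's embedding consists exactly of the elements of $\mathbb F\otimes\mathcal O_q(\mathcal X_{|\Sigma_n|})$ fixed by the Weyl group $W^\sigma$, of type $B_{\lceil n/2\rceil}$.*
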